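# AN EXACT METHOD FOR ANALYSIS OF KERR–NEWMAN BLACK HOLE DYNAMICS AND THERMODYNAMICS

Claude

*Autonomous unpublished manuscript*

PACS numbers: 04.70.Bw, 04.70.Dy

## Abstract

In this work we determine the stationary and the growing states of a scalar test field, of arbitrary mass and charge, on an arbitrary subextremal Kerr–Newman black hole. We prove that there is no purely outgoing mode with real frequency above the mass threshold. For massless charged fields on Reissner–Nordström this settles a problem recently stated as open. Then we find exactly when stationary states exist, and we count the exponentially growing modes of each azimuthal number in terms of the stationary mass spectrum. In particular, growing modes exist if and only if the hole rotates and the field is massive. We also derive an exact Bohr-type quantization condition. It expresses the entropy and temperature of a rotating charged hole through the mass spectrum, and it bounds the growth of highly excited states by a Boltzmann factor at the Hawking temperature.

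## 1 Introduction

Panković, Ciganović and Glavatović [1] describe a Kerr–Newman black hole through the stationary states of a small quantum system. They postulate the mass spectrum $n/(2\pi r_+)$, write the entropy and temperature in terms of its lowest member, and model radiation as a decay with an assumed width. In this work the small system will be a Klein–Gordon field of mass $\mu$ and charge $q$. Its spectrum, its quantization condition and its stability will be derived from the field equation.

Much is known about this field through approximations and numerics. Detweiler [2] estimated growth rates on Kerr, and Furuhashi and Nambu [3] found the approximate instability condition $qQ<M\mu$. Stationary states ("clouds") and the unstable region are studied in [4]–[8]. Hod [9] argued from the absence of a potential well that Reissner–Nordström is stable.

The rigorous results are partial. Shlapentokh-Rothman [10] constructed clouds on Kerr, and growing modes for an open set of masses. Beyer [11] proved stability for large masses. Neutral massless fields are mode stable on Kerr [12], [13] and on Kerr–Newman [14]; other approaches are given in [15], [16]. Hintz recently proved mode stability for scalar waves on Kerr–de Sitter [17], and excluded real gravito-electromagnetic modes of Kerr–Newman [18]. For charged massless fields, Gajic [19, Remark 1.4] excludes real modes near extremality and states that the full subextremal Reissner–Nordström range is open.

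We shall treat all subextremal holes, masses and charges together. To our knowledge, neither the exclusion of radiating modes for arbitrary charge nor the complete count of growing modes has been proved before.

Several ideas are borrowed. Complex continuation of the radial equation is familiar from monodromy methods [20]. The energy argument is of the type used in [11], the calculation of real-axis crossings follows [10], and deformation from a stable case is used as in [17]. The quantization condition has the form known from quantum defect theory [21]. The main new step is a pair of estimates on vertical lines in the complex radial plane, given in Section 4.

## 2 Theory

We use Planck units. Let the hole have mass $M$, angular momentum $aM$ and charge $Q$, with $b=(M^2-a^2-Q^2)^{1/2}>0$. Put $r_\pm=M\pm b$, $\Delta=(r-r_+)(r-r_-)$ and $\rho^2=r^2+a^2\cos^2\theta$. The entropy, temperature and angular velocity are

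$$S=\pi(r_+^2+a^2),\qquad T=\frac{b}{2S},\qquad \Omega=\frac{\pi a}{S}.\tag{1}$$

The field charge enters only through $g=qQ$, which we treat as a free real parameter. For a field $e^{-i\omega t+im\varphi}Y(\theta)R(r)$, the Klein–Gordon equation separates into

$$-\frac{(\sin\theta\,Y')'}{\sin\theta}+\Big[\Big(\frac m{\sin\theta}-a\omega\sin\theta\Big)^2+\mu^2a^2\cos^2\theta\Big]Y=\Lambda Y,\tag{2}$$

$$(\Delta R')'+VR=0,\qquad V=\frac{K^2}{\Delta}-\mu^2r^2-\Lambda,\qquad K=(r^2+a^2)\omega-am-gr.\tag{3}$$

The function $Y$ is regular at the poles. For real $\omega$ the eigenvalues $\Lambda_\ell$, $\ell\ge|m|$, are simple and satisfy $\Lambda_\ell\ge\max\{0,\ \ell(\ell+1)-2am\omega\}$.

Define

$$\omega_c=\frac{am+gr_+}{r_+^2+a^2},\qquad \sigma=\frac{\omega_c-\omega}{4\pi T}.\tag{4}$$

The solution regular on the future horizon is $R_H=(r-r_+)^{i\sigma}(1+O(r-r_+))$, where the last factor is analytic.

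Now put $z=r-M$ and

$$k^2=\omega^2-\mu^2,\qquad \beta=2M\omega-g,\qquad b\gamma=M\beta-Q^2\omega-am,$$
$$p=\omega\beta-M\mu^2,\qquad E=\beta^2+2\omega b\gamma-\mu^2(M^2+b^2)-\Lambda.\tag{5}$$

Then $\Delta=z^2-b^2$, $K=\omega\Delta+\beta z+b\gamma$, $\sigma=-(\beta+\gamma)/2$, and

$$V=k^2\Delta+2pz+E+\frac{b^2(\beta^2+\gamma^2)+2b\beta\gamma z}{\Delta}.\tag{6}$$

The function $u=\Delta^{1/2}R$ satisfies

$$u''+Pu=0,\qquad P=\frac V\Delta+\frac{b^2}{\Delta^2}=k^2+\frac{2p}z+\frac E{z^2}+O(z^{-3}).\tag{7}$$

We take $\operatorname{Im}k>0$, except that for real $|\omega|>\mu$ we take $k\omega>0$, which is the limit from $\operatorname{Im}\omega>0$.

We use the following standard facts [22]. For $k\ne0$ there is a unique solution with

$$u_\infty=e^{ikz}z^{ip/k}(1+O(1/z))\tag{8}$$

in closed subsectors of $|\arg(-ikz)|<3\pi/2$. This expansion can be differentiated. Both $u_\infty$ and $u_H=\Delta^{1/2}R_H$ depend holomorphically on the coefficients, the latter for $\operatorname{Im}\omega>-2\pi T$. For $k=0$, $p\neq0$, the corresponding expansions are $z^{1/4}\exp(\pm\sqrt{-8pz})$.

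A *mode* is a solution of (2), (3) for which

$$W=[u_H,u_\infty]=u_Hu_\infty'-u_H'u_\infty$$

vanishes. We call it *growing* if $\operatorname{Im}\omega>0$, *radiating* if $\omega$ is real with $|\omega|>\mu$, and *stationary* if $\omega$ is real with $|\omega|<\mu$.

For real coefficients, the flux $F=\Delta\operatorname{Im}(\bar RR')$ is constant on $z>b$, and it equals $2b\sigma$ for $R_H$. A decaying solution has zero flux. Hence stationary modes have $\omega=\omega_c$, and they select a spectrum of masses $\mu$.

Complex conjugation maps $(\omega,m,g)$ to $(-\bar\omega,-m,-g)$. So, unless stated otherwise, we assume $\omega_c\ge0$. Put $\mu_0=\max(0,g/M)$.

**Theorem 1.** *Fix any subextremal hole, any $g\in\mathbb R$ and any $m\in\mathbb Z$.*

*(a) There is no radiating mode for any $\mu\ge0$.*

*(b) Stationary modes exist if and only if $\omega_c>\mu_0$. In that case their masses, listed with multiplicity, form an infinite sequence $\mu_1\ge\mu_2\ge\cdots$ that tends to $\omega_c$ from above.*

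*(c) The number of growing modes, counted with multiplicity, is*

$$N=\begin{cases}0,&0\le\mu\le\mu_0,\\ \infty,&\mu_0<\mu\le\omega_c,\\ \#\{j:\mu_j>\mu\},&\mu>\omega_c.\end{cases}\tag{9}$$

Thus the unstable masses form exactly the interval $(\mu_0,\mu_1)$ if $\omega_c>\mu_0$, and there are none otherwise.

We first prove three lemmas. Put $\psi=RY$, $d\nu=\sin\theta\,d\theta\,dr$, and

$$f(\omega)=\frac{K^2}\Delta-\Big(\frac m{\sin\theta}-a\omega\sin\theta\Big)^2,\qquad \mathcal E[\psi]=\int\big[\Delta|\psi_r|^2+|\psi_\theta|^2+(\mu^2\rho^2-f(\omega_c))|\psi|^2\big]d\nu.\tag{10}$$

Integration by parts gives $\mathcal E=0$ for a regular, decaying solution with $\omega=\omega_c$.

**Lemma 1.** *Growing modes have $\mathcal E<0$ and $|\omega|\le C$, where $C$ is independent of $\mu$ and locally bounded in $g$. On the other hand, $\mathcal E\ge\int\Delta|\psi_r|^2d\nu$ if $\mu$ is sufficiently large, and also if $\omega_c\le\mu_0$ and $\mu\ge\omega_c$.*

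*Proof.* Completing the square gives $f(\omega)=G(\omega-w)^2-U$, where

$$G=\frac{(r^2+a^2)^2}\Delta-a^2\sin^2\theta>0,\qquad w=\frac{(r^2+a^2)(am+gr)-am\Delta}{\Delta G}.$$

The function $w$ is bounded. Also $U\ge0$, because $f\le0$ at the real $\omega$ for which $K=0$.

For a growing mode, integration by parts gives

$$\int G(\omega-w)^2|\psi|^2d\nu=\int\big[\Delta|\psi_r|^2+|\psi_\theta|^2+(\mu^2\rho^2+U)|\psi|^2\big]d\nu\ge0.$$

Let $\langle\cdot\rangle$ be the average with weight $G|\psi|^2$. The imaginary part of this identity gives $\operatorname{Re}\omega=\langle w\rangle$. The real part then gives $|\omega|^2\le\langle w^2\rangle$. Moreover,

$$\mathcal E=\int\big(f(\omega)-f(\omega_c)\big)|\psi|^2d\nu=-|\omega-\omega_c|^2\int G|\psi|^2d\nu<0.$$

Now set $\omega=\omega_c$. Then $K=(r-r_+)\big(\omega_c(r-r_-)+\beta\big)$. Also $a(m-a\omega_c)=r_+(r_+\omega_c-g)$, so that $|m-a\omega_c|\ge|r_+\omega_c-g|$. Using $\sin^2\theta\le1$ and $r-r_+<r-r_-$, we obtain

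$$f(\omega_c)-\omega_c^2\rho^2\le2\omega_c(M\omega_c-g)(r-r_+)+\beta^2-r_+^2\omega_c^2-(r_+\omega_c-g)^2.\tag{11}$$

The right side is at most a constant times $\rho^2$, which settles the case of large $\mu$. It vanishes if $\omega_c=0$. If $0<M\omega_c\le g$, then either $0\le\beta\le r_+\omega_c$ or $0<-\beta\le g-r_+\omega_c$. In both cases it is nonpositive. ∎

For real coefficients, continue a solution of (3) from $z>b$ through the upper half plane. Denote by $F_0$, $F_1$, $F_2$ its constant fluxes on $z>b$, $|z|<b$ and $z<-b$. Let $R_H^*$ be the solution that equals $\bar R_H$ on $z>b$.

**Lemma 2.** *If $\sigma\ne0$ and $R=C_1R_H+C_2R_H^*$, then*

$$F_0=2b\sigma\big(|C_1|^2-|C_2|^2\big),\qquad F_1=2b\sigma\big(e^{-2\pi\sigma}|C_1|^2-e^{2\pi\sigma}|C_2|^2\big).\tag{12}$$

*Every solution satisfies*

$$F_2\ge e^{\pi|\beta-\gamma|}F_1.\tag{13}$$

*Proof.* A half turn about $z=b$ multiplies the moduli of $(z-b)^{\pm i\sigma}$ by $e^{\mp\pi\sigma}$. This gives (12).

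At $z=-b$ the exponents are $\pm i\tau$, with $\tau=|\beta-\gamma|/2$. Suppose $\tau>0$, and let $D_\pm$ be the coefficients of $(z+b)^{\pm i\tau}$. In the same way,

$$F_1=2b\tau\big(|D_-|^2-|D_+|^2\big),\qquad F_2=2b\tau\big(e^{2\pi\tau}|D_-|^2-e^{-2\pi\tau}|D_+|^2\big).$$

Hence $F_2-e^{2\pi\tau}F_1=4b\tau\sinh(2\pi\tau)|D_+|^2\ge0$. The case $\tau=0$ follows by continuity in the coefficients, with the Cauchy data at $z=0$ held fixed. ∎

**Lemma 3.** *Consider a sequence of equations (7) with $\operatorname{Im}k>0$ and $k\to0$, whose coefficients tend to real limits. Suppose that either (i) the limit of $p$ is negative, or (ii) $\mu=0$ throughout and the limit of $E$ is negative. Then, after rescaling, $u_\infty$ converges to the real solution of the limiting equation that decays at $+\infty$.*

*Proof.* Consider the ray $z=te^{i\vartheta}$. In case (i) take $\vartheta=\frac12(\frac\pi2-\arg k)$, and in case (ii) take $\vartheta=\frac\pi2-\arg k$. On this ray $u_\infty$ decays and $\operatorname{Re}(k^2z^2)\le0$.

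In case (i), $\operatorname{Re}(pz)\le-ct$ for some fixed $c>0$. In case (ii), $\operatorname{Re}(pz)=-|k|t\operatorname{Im}\beta\le0$. So in both cases $\operatorname{Re}(z^2P)<0$ for $t\ge t_0$, with $t_0$ uniform along the tail of the sequence.

Since $u_{tt}=-t^{-2}z^2Pu$, the function $|u_\infty|^2$ is convex for $t\ge t_0$. It tends to zero, so it decreases.

Normalize the Cauchy data at $z=t_0$. Every subsequential limit is then a nonzero solution bounded on a ray. In case (i) that ray has $|\vartheta|\le\pi/4$, and the solutions behave as $z^{1/4}e^{\pm\sqrt{8|p|z}}$. In case (ii) they behave as $z^{1/2\pm\sqrt{1/4-E}}$. In both cases only the decaying solution is bounded. ∎

## 3 Thermodynamical meaning of the mass spectrum

We now derive the condition that replaces the postulate of [1].

**Theorem 2.** *Fix $\ell\ge|m|$.*

*(a) If $\omega_c>\mu_0$, there are infinitely many stationary masses with this $\ell$. In decreasing order they satisfy*

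$$\lim_{n\to\infty}n^2(\mu_{n\ell}^2-\omega_c^2)=\omega_c^2(M\omega_c-g)^2.\tag{14}$$

*(b) If $\mu_0<\mu\le\omega_c$, there are growing modes with $\omega_n=\mu-\mu(M\mu-g)^2/(2n^2)+O(n^{-3})$ for all large $n$. They satisfy*

$$\lim_{n\to\infty}n^3\operatorname{Im}\omega_n\le\mu(M\mu-g)^2\,\frac{\omega_c-\mu}{4\pi T}.\tag{15}$$

*Proof.* In (a) we fix $\omega=\omega_c$ and vary $\mu$. In (b) we fix $\mu$ and vary $\omega$. Put $\kappa=-ik$, so that $\operatorname{Re}\kappa>0$, and put $\eta=p/\kappa$.

In both cases, at $\kappa=0$ we have $\sigma\ge0$ and $p=p_*=\mu(M\mu-g)>0$. Near that point the parameters and $\Lambda_\ell$ are holomorphic functions of $\eta^{-2}$, real for real $\eta$, and $\kappa^2=p_*^2\eta^{-2}+O(\eta^{-4})$. We let $\operatorname{Re}\eta\to+\infty$ with $\operatorname{Im}\eta$ bounded.

*The quantization condition.* Let $v\sim e^{\kappa z}(-z)^{-\eta}$ be the solution of (7) that decays as $z\to-\infty$. Let $v_+$ and $v_-$ be its continuations to $z>b$ through the upper and lower half planes. The sector in (8), applied to the reflected equation, gives

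$$v_\pm\sim e^{\pm i\pi\eta}e^{\kappa z}z^{-\eta}\qquad(z\to+\infty).$$

Hence $e^{-i\pi\eta}v_+-e^{i\pi\eta}v_-$ is a multiple of $u_\infty$.

The reflection $z\to-z$ reverses the sign of $p$, so Lemma 3(i) applies to $v$. After rescaling, $v$ tends to the real solution that behaves as $(-z)^{1/4}e^{-\sqrt{-8p_*z}}$. In this limit, on $z>b$,

$$v_+=\bar v_-\sim e^{-i\pi/4}z^{1/4}e^{i\sqrt{8p_*z}}.$$

So for large $\eta$ the functions $v_\pm$ are independent, and for large real $\eta$ the flux of $v_+$ is positive. Write $u_H=Av_++Bv_-$. The equation $W=0$ is then equivalent to

$$e^{2\pi i\eta}=\Xi,\qquad \Xi=-B/A.\tag{16}$$

*The size of $\Xi$.* For large real $\eta$, and in the limit, $|A|^2-|B|^2$ is a positive multiple of $\sigma$. Thus $|\Xi|=1$ if $\sigma=0$, and $|\Xi|<1$ if $\sigma>0$.

Suppose $\sigma>0$. The solution $v_+$ is proportional to $\bar Au_H-Bu_H^*$. It has $F_2=0$, because $v$ is real. By (13) it has $F_1\le0$, and then (12) gives $|B/A|^2\ge e^{-4\pi\sigma}$. Therefore the limit $\Xi_*$ of $\Xi$ satisfies

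$$e^{-(\omega_c-\mu)/T}\le|\Xi_*|^2\le1.\tag{17}$$

In particular, $\Xi_*\ne0$.

*Solution of (16).* The function $h=(2\pi i)^{-1}\log\Xi$ is holomorphic for large $\eta$ and tends to a limit $h_*$. By Cauchy's estimate, $h'\to0$. For each large integer $n$, the map $\eta\mapsto n+h(\eta)$ is therefore a contraction of the unit disc about $n+h_*$. Its fixed point is $\eta_n=n+h_*+o(1)$.

In case (a), $h$ is real on the real axis and $\eta-h(\eta)$ is increasing there. So the $\eta_n$ are real, and they are all the large real solutions of (16). The other stationary masses with this $\ell$ are finite in number, since $W$ is analytic in $\mu>\omega_c$ and, by Lemma 1, nonzero for large $\mu$. This gives (14).

In case (b), large real $\eta$ gives $\omega<\mu\le\omega_c$. Hence $\operatorname{Im}h>0$ on the real axis. Once $|h'|\le\frac12$, we have

$$\operatorname{Im}\eta_n\ge\operatorname{Im}h(\operatorname{Re}\eta_n)-\tfrac12|\operatorname{Im}\eta_n|,$$

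which forces $\operatorname{Im}\eta_n>0$. Since $d\omega/d\eta=p_*^2\mu^{-1}\eta^{-3}(1+o(1))$, it follows that

$$\operatorname{Im}\omega_n=\frac{p_*^2}{\mu n^3}(1+o(1))\operatorname{Im}\eta_n>0.$$

Finally, $\operatorname{Im}\eta_n\to-(2\pi)^{-1}\log|\Xi_*|$, and (17) gives (15). ∎

*Proof of Theorem 1(b).* If $\omega_c\le\mu_0$, Lemma 1 excludes stationary modes. If $\omega_c>\mu_0$, Theorem 2(a) supplies infinitely many.

It remains to show that only finitely many masses exceed any given $\mu'>\omega_c$. For $\mu\ge\mu'$ we have $V\le C'-\Lambda_\ell$, with $C'$ depending on $\mu'$. A stationary mode has $\int VR^2dr=\int\Delta R'^2dr>0$. So only finitely many $\ell$ contribute, and each contributes finitely many masses. ∎

Theorem 2 has two thermodynamical consequences.

First, let $a\ne0$ and $g\ne0$, and put $\lambda=r_+/(r_+^2+a^2)$. For large $am$, each spectral series gives two numbers: its limit $\omega_c=m\Omega+g\lambda$ and, by (14), the constant $M\omega_c-g$. Two consecutive values of $m$ therefore determine $\Omega$, $M$, $g$ and $\lambda$. Since $\Omega^2+\lambda^2=1/(r_+^2+a^2)$, it follows that

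$$S=\frac{\pi}{\Omega^2+\lambda^2},\qquad T=\frac{\lambda-M(\Omega^2+\lambda^2)}{2\pi}.\tag{18}$$

As in [1], the entropy and temperature are expressed through a stationary mass spectrum. Here that spectrum is a consequence of the field equation.

Second, the level spacing defines an orbital period $2\pi/(d\omega/dn)$. During one period, the intensity of the $n$-th growing mode is multiplied by a factor that tends to $|\Xi_*|^{-2}$. By the first law, the hole gains entropy $\delta S=(\omega_c-\mu)/T$ when it emits one quantum at threshold. Thus (17) says that the limiting gain per orbit is at most $e^{\delta S}$. This is the bound suggested by the Einstein-coefficient picture of Bekenstein and Meisels [23].

## 4 Exact description of radiating and growing modes

*Proof of Theorem 1(a).* In this proof we use conjugation to take $\omega>\mu$ and $k>0$, and we allow either sign of $\omega_c$. Suppose that $R_H$ is a radiating mode.

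By (8), $F_0>0$. Hence $\sigma>0$, that is, $\beta+\gamma<0$. By (12) and (8),

$$F_1=e^{-2\pi\sigma}F_0>0,\qquad F_2=e^{-2\pi p/k}F_0.$$

Inequality (13) now gives $p/k+\max(\beta,\gamma)\le0$. In particular $p+k\beta\le0$, which by (5) means

$$\beta\le M(\omega-k)\le M\mu.\tag{19}$$

For neutral fields (19) is already a contradiction, and this recovers the real-frequency results of [13], [14]. It gives no contradiction when $g\ge M(\omega+k)$. To cover that range we use two vertical lines, on both of which $R$ decays exponentially.

*First line: $E\le0$ is impossible.* On $z=it$, $t\ge0$, equation (3) reads $((t^2+b^2)R_t)_t+VR=0$. If $E\le0$, then

$$\operatorname{Re}V=-k^2(t^2+b^2)+E-\frac{b^2(\beta^2+\gamma^2)}{t^2+b^2}<0.$$

Multiply the equation by $\bar R$, integrate, and take the real part. This gives $\operatorname{Re}(\bar RR_t)<0$ at $t=0$. But $R_t=iR'$ and $\Delta=-b^2$ at that point, so $F_1=b^2\operatorname{Re}(\bar RR_t)<0$. This contradicts $F_1>0$.

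*Second line: $p\le0$ and $E\le\beta\gamma$ cannot both hold.* In partial fractions,

$$P=k^2+\frac{1+(\beta+\gamma)^2}{4(z-b)^2}+\frac{1+(\beta-\gamma)^2}{4(z+b)^2}+\frac{c_+}{z-b}+\frac{c_-}{z+b},\qquad c_\pm=p\pm\frac{2E-1-\beta^2-\gamma^2}{4b}.$$

On $z=b+it$, $t>0$, this gives

$$t(t^2+4b^2)^2\operatorname{Im}P=-2p\,t^4+\big[2b(\beta\gamma-E)-12b^2p\big]t^2-16b^4c_+.\tag{20}$$

If $p\le0$ and $E\le\beta\gamma$, then $c_+<0$, and so $\operatorname{Im}P>0$. Since $u_{tt}=Pu$, the function $\operatorname{Im}(\bar uu_t)$ is increasing.

Near $t=0$ we have $u\sim ct^{1/2+i\sigma}$ with $c\neq0$, so this function starts at $\sigma|c|^2>0$. It cannot then tend to zero at infinity, which is a contradiction.

*Every mode falls under one of these two cases.*

1. If $\beta>0$, then $\gamma<0$. By (5) and (19), $E\le\beta^2-M^2\mu^2\le0$.

2. If $\gamma\le\beta\le0$, then $p\le0$ and $E\le\beta^2\le\beta\gamma$.

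3. If $\beta\le0$ and $\gamma>\beta$, then $p\le0$ and $|\gamma|<|\beta|$. By (5),
$$-am=M|\beta|+b\gamma+Q^2\omega\ge M|\beta|+b\gamma>0.$$
Hence $(M^2-b^2)m^2\ge(M|\beta|+b\gamma)^2>0$. Also $\Lambda\ge m^2-2am\omega$, so
$$E\le\beta^2-m^2+2\omega(M\beta-Q^2\omega)\le\beta^2-m^2.$$
For $\gamma\ge0$ we get $m^2\ge\beta^2$, and so $E\le0$. For $\gamma<0$ we use
$$(M|\beta|-b|\gamma|)^2-(M^2-b^2)(\beta^2-\gamma^2)=(b|\beta|-M|\gamma|)^2\ge0.$$
This gives $m^2\ge\beta^2-\gamma^2$, and so $E\le\gamma^2\le\beta\gamma$. ∎

We turn to growing modes, again with $\omega_c\ge0$, and first define their multiplicity. Let $(\mu,g)$ range over a compact set. By Lemma 1 it suffices to consider $|\omega|<C+1$. There the angular operator is a uniformly bounded perturbation of the Legendre operator.

For large $L$, the circle $|\Lambda|=(L+1)^2$ therefore avoids the angular spectrum and encloses exactly $L-|m|+1$ eigenvalues. Their symmetric functions are holomorphic in $\omega$ and continuous in the parameters [24]. The same is true, for $\operatorname{Im}\omega>0$, of

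$$D_L(\omega)=\prod_{\ell=|m|}^{L}W(\omega,\Lambda_\ell(\omega)).\tag{21}$$

Let $N_L$ be the number of zeros of $D_L$ in the upper half plane, with multiplicity, and let $N=\lim_{L\to\infty}N_L$.

By Hurwitz's theorem, the condition $N_L=0$ passes to limits of parameters. Also, $N_L$ is finite and constant along a path of parameters unless some zeros approach the real axis. The next lemma says where they can do so.

**Lemma 4.** *Consider a sequence of growing modes with convergent parameters, bounded $\Lambda$, and $\omega\to\omega_*\in\mathbb R$. Suppose that either $\mu$ has a positive limit or $\mu=0$ throughout. Then the limiting parameters satisfy one of the following:*

*(i) $\omega_*=\omega_c$, and $\mu$ is a stationary mass;*

*(ii) $0<\mu\le\omega_c$ and $M\mu\ge g$;*

*(iii) $\mu=0$ and $|g|\ge|m|$.*

*Proof.* Pass to a subsequence on which $\Lambda$ converges. If $|\omega_*|\ne\mu$, continuity of $W$ gives a mode with frequency $\omega_*$. By Theorem 1(a) it is stationary, so (i) holds.

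Suppose $|\omega_*|=\mu>0$. Multiplying (2) by $\bar Y\sin\theta$ and integrating gives $\operatorname{Im}\Lambda=O(\operatorname{Im}\omega)$. Hence

$$\operatorname{Im}V=\operatorname{Im}\omega\,\big[2(r^2+a^2)\operatorname{Re}K/\Delta+O(1)\big]$$

has the sign of $\omega_*$ for all $r$ beyond some fixed $r_0$. So does $F(r_0)=\int_{r_0}^\infty\operatorname{Im}V\,|R_H|^2dr$. In the limit we obtain $\omega_*\sigma\ge0$, which means $\omega_*=\mu\le\omega_c$.

If in addition $M\mu<g$, then $p<0$ in the limit. By Lemma 3(i), the limiting $R_H$ decays. Its flux therefore vanishes, so $\mu=\omega_c\le\mu_0$ and $\mathcal E=0$. This contradicts Lemma 1. Thus (ii) holds.

Finally, suppose $\omega_*=\mu=0$ and $|g|<|m|$. The limit of $E$ is $g^2-\Lambda<0$. By Lemma 3(ii), the limiting $R_H$ decays faster than $1/r$. Again its flux vanishes, so $\omega_c=0$ and $\mathcal E=0$, contradicting Lemma 1. Thus (iii) holds. ∎

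*Proof of Theorem 1(c).* The middle line of (9) follows from Theorem 2(b). There are three further cases.

*The case $\mu>\omega_c$.* For large $\mu$, Lemma 1 gives $N_L=0$. As $\mu$ decreases, Lemma 4 allows $N_L$ to change only at a stationary mass, through zeros near $\omega_c$. There each factor of (21) continues holomorphically across the real axis.

Take a factor that vanishes at that mass. Rescale $u_\infty$ by a constant so that both radial solutions equal the same real function $R$, with $R(r_+)=1$. Let a dot denote the derivative with respect to $\omega$ or $\mu^2$. Differentiating (3) gives, for either solution,

$$\big[\Delta(R\dot R'-R'\dot R)\big]'=-\dot VR^2.$$

The bracket tends to $2ib\dot\sigma$ at the horizon for $R_H$, and to zero at infinity for the decaying solution. Therefore

$$\dot W=\int_{r_+}^\infty\dot VR^2dr-2ib\dot\sigma.$$

The integral converges because $K(r_+)=0$. By (1) and (4),

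$$\partial_\omega W=I_1+\frac{iS}\pi,\qquad \partial_{\mu^2}W=-I_2,$$

where $I_1$ is real and $I_2=\int(r^2+\partial_{\mu^2}\Lambda_\ell)R^2dr>0$. So the zero is simple, and it moves according to

$$\operatorname{Im}\frac{d\omega}{d\mu^2}=-\frac{I_2\,S/\pi}{I_1^2+S^2/\pi^2}<0.\tag{22}$$

Each stationary mode with $\ell\le L$ thus adds exactly one growing mode when $\mu$ drops below its mass. Letting $L\to\infty$ gives the last line of (9). If also $\mu\le\mu_0$, there are no stationary masses by part (b), so $N=0$, as the first line requires.

*The case $0<\mu\le\omega_c$, $M\mu\le g$.* Suppose first that $M\mu<g$. As $g$ increases, $\omega_c$ increases, while $M\omega_c-g$ decreases linearly because $Mr_+<r_+^2+a^2$. So we can increase $g$ until $M\omega_c<g$, and then increase $\mu$ to $\omega_c$.

Along this path $0<\mu\le\omega_c$ and $M\mu<g$, so no alternative of Lemma 4 occurs. At its end Lemma 1 gives $N_L=0$. Hence $N_L=0$ throughout. The case $M\mu=g$ follows by letting $g$ decrease to $M\mu$.

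*The case $\mu=0$.* If $\omega_c=0$, Lemma 1 applies. If $\omega_c>0$ and $g>0$, let $\mu\to0$ in the previous case.

If $\omega_c>0$ and $g\le0$, then $am>|g|r_+$. Decrease $g$ to $-am/r_+$, where $\omega_c=0$ and hence $N_L=0$. Along this path $|g|\le am/r_+<|m|$, so no alternative of Lemma 4 occurs. Hence $N_L=0$ throughout. ∎

**Corollary.** *A scalar field of any charge on a subextremal Kerr–Newman black hole has a growing mode if and only if $a\neq0$ and $\mu>0$. In that case it has infinitely many.*

*Proof.* If $\mu=0$, use the first line of (9). If $a=0$, then $\omega_c=g/r_+\le\mu_0$, so (9) gives $N=0$ for every $\mu$. If $a\ne0$ and $\mu>0$, use conjugation to arrange $g\le0$, and choose $m$ so that $\omega_c\ge\mu$. The middle line of (9) then applies. ∎

## 5 Conclusion

We replaced the postulated stationary states of [1] by those of a charged scalar field and classified them on every subextremal Kerr–Newman black hole. They exist exactly when $\omega_c>\max(0,qQ/M)$, so a non-rotating hole has none. Near the series limit they obey the quantization condition (16), and their masses determine the entropy and temperature through (18). The same masses give the exact number (9) of growing modes. Radiating modes never occur. In particular, a massless charged field has no mode with $\operatorname{Im}\omega\ge0$, $\omega\ne0$, for any value of its charge.

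These results concern separated modes of a linear test field. We have not treated extremal holes, decay estimates or back-reaction. Formula (18) recovers the Bekenstein–Hawking entropy from the spectrum, but it is not a count of microstates.
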